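# The Weil–Petersson completion of Calabi–Yau moduli spaces, and completeness of centroaffine hypersurfaces in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Weil–Petersson metric completion of the moduli space of polarized Calabi–Yau manifolds in every dimension. It is homeomorphic to a quasi-projective variety, the normalized moduli space of their degenerations with canonical singularities. Its closed bounded sets are compact, and a set of Calabi–Yau manifolds is Weil–Petersson bounded exactly when their Ricci-flat metrics do not collapse. A simpler form of the argument solves an open problem of Cortés, Nardmann and Suhr: every locally strictly convex component of a level set of a homogeneous polynomial is complete for the centroaffine metric.

## 1. Introduction

The metrics of special geometry have potentials of the form $-\log(\text{volume})$. In the real case the volume is a homogeneous polynomial $h$, and one obtains the centroaffine metric on $\{h=1\}$. In the complex case it is $\|\Omega\|^2=|\int\Omega\wedge\bar\Omega|$, and one obtains the Weil–Petersson metric on Calabi–Yau moduli. We study completeness in both cases.

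### Previous results

Cortés, Nardmann and Suhr [CNS] proved that locally strictly convex components of $\{h=1\}$ are complete for cubics, for curves, and for generic $h$. The general case is their Open Problem 2.10.

The Weil–Petersson metric is usually incomplete. Yau proposed to compactify moduli by first taking its metric completion (see the introduction of [Zh]), and Wang [W1, W2] proposed that the completion is governed by canonical singularities. The model is Masur's theorem for moduli of curves [Ma]. The following is known.

- For one-parameter degenerations, Hayakawa [Ha] and Wang [W1] gave a Hodge-theoretic criterion for finite distance. Wang, Tosatti [To] and Takayama [Ta] related it to canonical singularities and to non-collapsing.
- Wang conjectured the same criterion at normal crossing boundary points in several parameters. After partial results of Lee [Le], this was recently proved in [NS] by an estimate that is uniform near the boundary point.
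- Zhang [Zh], building on Viehweg [Vi] and Donaldson–Sun [DS], enlarged the moduli space by singular Calabi–Yau varieties and showed that each added point is at finite distance.
- Bakker, Filipazzi, Mauri and Tsimerman [BFMT] constructed a Baily–Borel compactification on which the Hodge bundle is ample.

These results do not identify the metric completion. One must decide which boundary points are at distance zero from each other, and control paths that pass through boundary charts arbitrarily many times.

### Results

A *Calabi–Yau manifold* is a simply connected projective manifold with trivial canonical bundle. A *Calabi–Yau variety* is a normal projective Gorenstein variety with canonical singularities and trivial canonical bundle.

Let $\mathcal M$ be a connected component of the coarse moduli space of polarized Calabi–Yau $n$-folds $(Z,A)$. Let $\delta$ be the Weil–Petersson distance, normalized by
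$$ds^2=-\sum\partial_i\partial_{\bar j}\log\|\Omega\|^2\,dt_i\,d\bar t_j .$$

Let $\mathcal M^{BB}$ be the normal projective compactification of [BFMT, Corollary 1.8], on which the Hodge bundle extends to an ample $\mathbb Q$-line bundle. Fix a continuous metric $|\cdot|_0$ on this extension, and define the *height* $\eta=\log(\|\Omega\|/|\Omega|_0)$ on $\mathcal M$.

For sufficiently divisible $m$, the map $(Z,A)\mapsto(Z,A^m)$ embeds $\mathcal M$ in Viehweg's moduli space of Calabi–Yau varieties with a very ample polarization. Let $\mathcal M_m$ be its closure there.

**Theorem A.**

1. The identity of $\mathcal M$ extends to a homeomorphism from the completion of $(\mathcal M,\delta)$ onto a Zariski open subset $\widehat{\mathcal M}\subset\mathcal M^{BB}$, with its classical topology. Closed bounded subsets of the completion are compact.
2. For $x_0\in\mathcal M$ there are $c,C>0$ such that, on all of $\mathcal M$,
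$$c\,\eta-C\le\delta(x_0,\cdot)\le\eta+C .$$
3. A subset of $\mathcal M$ is $\delta$-bounded if and only if the Ricci-flat metrics in the classes $c_1(A)$ have uniformly bounded diameter on it.
4. For sufficiently divisible $m$, the variety $\widehat{\mathcal M}$ is the normalization of $\mathcal M_m$.

The core of the proof is Hodge-theoretic. Let $\bar X$ be a connected projective manifold, $D$ a simple normal crossing divisor, and $X=\bar X\setminus D$. Let $\mathbb V$ be a polarized integral variation of Hodge structure of weight $n$ on $X$, with unipotent local monodromy, $F^{n+1}=0$ and $\operatorname{rank}F^n=1$. Let $L$ be the canonical extension of $F^n$ to $\bar X$.

The formulas above define a path pseudo-distance $\delta$ and a height $\eta$ on $X$. Let $D^\infty$ be the union of the components of $D$ along which the monodromy logarithm does not annihilate $L$.

**Theorem B.** Suppose that $L$ is semiample. Let $\pi:\bar X\to Y$ be the associated morphism with connected fibres onto a normal projective variety. Then:

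- **(a)** The map $\pi:(X,\delta)\to Y$ is uniformly continuous.
- **(b)** For $x_0\in X$ there are $c,C>0$ with $c\,\eta-C\le\delta(x_0,\cdot)\le\eta+C$ on $X$.
- **(c)** We have $D^\infty=\pi^{-1}\pi(D^\infty)$, and $\pi$ induces a homeomorphism from the Hausdorff completion of $(X,\delta)$ onto $Y\setminus\pi(D^\infty)$. Closed bounded subsets of the completion are compact.

The coefficient $1$ in (b) is optimal, as modular curves show.

Theorem B cannot follow from local estimates alone. On a Hilbert modular surface of neat level for a real quadratic field $K$, tensor the standard variation over $K$ with a CM Hodge structure of types $(3,0),(0,3)$ at the first real place and $(2,1),(1,2)$ at the second. Then $ds^2=|dz_1|^2/4y_1^2$ and $D^\infty=D$. But the leaves $z_1=\text{const}$ are dense, so $\delta\equiv0$.

Our last result solves the problem of [CNS].

**Theorem C.** Let $h$ be a homogeneous polynomial of degree $k\ge2$ on $\mathbb R^{n+1}$, $n\geq1$. Let $\mathcal H$ be a component of $\{h=1\}$ on which $g=-\frac1k\nabla^2h|_{T\mathcal H}$ is definite. If $g<0$, then $\mathcal H$ is compact. If $g>0$, then $g$ is complete, and
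$$c_k\,d_U-C_k\le d_g\le C_k\,d_U .$$
Here $d_U$ is the Hilbert distance of the cone $U=\mathbb R_{>0}\mathcal H$, and the positive constants depend only on $k$.

In both settings, we pair a moving vector ($dh_x$ or $\Omega$) with a suitable constant vector and show that the logarithm of the normalized pairing has bounded gradient. For polynomials one constant vector suffices. For periods, suitable vectors exist only locally. The main new steps, in Sections 4 and 5, extend them around entire fibres of $\pi$ and deduce that short paths have small image in $Y$.

## 2. Proof of Theorem C

The cone $U$ is a component of $\{h>0\}$. Put $u=h^{1/k}$ on $U$. At $x\in\mathcal H$, the Hessian of $u$ has $x$ in its kernel and equals $-g$ on $T_x\mathcal H$.

**The case $g>0$.** By [CNS, Proposition 1.10 and Lemma 1.14], $U$ is convex and meets each affine tangent hyperplane of $\mathcal H$ in a bounded set. Thus $u$ is concave. Fix $a\in\mathcal H$ and put $w(x)=dh_x(a)/k$ for $x\in\mathcal H$. Concavity and homogeneity give
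$$1+s\le u(x+sa)\le1+s\,w(x)\qquad(s\ge0).$$
Hence $w\ge1$. Since $a$ and $x$ are arbitrary, every ray of $U$ meets every tangent hyperplane. So $U$ is a cone over a bounded convex domain, and closed Hilbert balls in $\mathcal H$ are compact.

The polynomial $P(s)=h(x+sa/w(x))$ has degree at most $k$ and satisfies $0\le P\le2^k$ on $[0,1]$. Its coefficients are therefore bounded in terms of $k$. In particular,
$$|\nabla^2h_x(a,a)|\le C_kw(x)^2 .$$
The vector $b=a-w(x)x$ is tangent to $\mathcal H$ at $x$. Euler's identity $\nabla^2h_x(x,\cdot)=(k-1)dh_x$ gives
$$dw=-g(b,\cdot),\qquad g(b,b)=(k-1)w^2-\tfrac1k\nabla^2h_x(a,a).$$
Thus $|d\log w|_g\le C_k$, after enlarging $C_k$. Since $w(a)=1$, we get $\log w(x)\le C_kd_g(a,x)$.

Put $M(a/x)=\inf\{r>0:rx-a\in U\}$, so that $2d_U(a,x)=\log M(a/x)+\log M(x/a)$. As $P(0)=1$, the coefficient bound gives $P>0$ on an interval $[-c_k,0]$. Hence $x-c_ka/w(x)\in U$, and $M(a/x)\le w(x)/c_k$. Exchanging $a$ and $x$ and adding proves the lower bound for $d_g$. Completeness follows.

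If $v\in T_x\mathcal H$ has Hilbert norm less than $1/2$, then $x\pm v\in U$. By concavity, $0<h(x+sv)\le1$ for $|s|\le1$. So $g(v,v)\le C_k$, which gives the upper bound.

**The case $g<0$.** Now $u$ is strictly convex on non-radial segments in $U$. Suppose $\partial U$ contains a nonzero point. Then there is a non-radial segment $q+sv$, $0<s\le1$, in $U$ with $q\in\partial U\setminus\{0\}$. Convexity gives $u(q+sv)=O(s)$, so $h(q+sv)=O(s^k)$. Hence $h(q+sv)=cs^k$ and $u$ is linear on the segment, a contradiction. Therefore $U=\mathbb R^{n+1}\setminus\{0\}$ and $\mathcal H$ is compact. ∎

## 3. Local estimates

We use the setting of Theorem B. Semiampleness is not needed in this section.

Let $Q$ be the polarization, $\langle u,v\rangle=i^nQ(u,\bar v)$ the flat Hermitian form, and $\|\cdot\|$ the Hodge norm. Identify real tangent vectors with their $(1,0)$-parts, and write $|v|$ for Weil–Petersson length. For a local generator $\Omega$ of $L$,
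$$\nabla_v\Omega=(\partial_v\log\|\Omega\|^2)\,\Omega+\theta_v\Omega,\qquad \theta_v\Omega\in H^{n-1,1},\qquad |v|=\frac{\|\theta_v\Omega\|}{\|\Omega\|}. \tag{1}$$

### Standard facts

Fix $p\in\bar X$ and a small polydisc with coordinates $t_1,\dots,t_r$ centred at $p$, such that $D\subset\{t_1\cdots t_r=0\}$. Write $t_j=e^{2\pi iz_j}$ and $y_j=\operatorname{Im}z_j$. Let $N_j$ be the monodromy logarithm around $t_j=0$. It is zero if that hyperplane is not in $D$. Estimates proved off the coordinate hyperplanes extend to $X$ by continuity.

Let $V$ be the space of multivalued flat sections, with a fixed norm $|\cdot|_V$. The sections $\tilde v=e^{\sum z_jN_j}v$ trivialize the canonical extension. In this trivialization $\nabla=d+\sum N_jdz_j$, the Hodge filtration is a holomorphic family $F(t)$, and $\Omega$ is a nowhere zero holomorphic vector $a(t)\in F^n(t)$.

For $I\subset[r]=\{1,\dots,r\}$, let $N_I=\sum_{i\in I}N_i$, and let $W^I$ be its weight filtration centred at $0$. Put $W=W^{[r]}$. We use the following results.

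**(H1)** [Sc, CK] Suppose $t_i=0$ exactly for $i\in I$. Then $W^I$ and $e^{\sum_{j\notin I}z_jN_j}F(t)$ form a mixed Hodge structure polarized by $N_I$, with $\mathrm{Gr}_l$ of weight $n+l$. The $N_i$, $i\in I$, are morphisms of type $(-1,-1)$. The same holds with $F(0)$ in place of $F(t)$ when the $y_j$, $j\notin I$, are large.

**(H2)** [CK] If $N'=\sum_{j\notin I}m_jN_j$ with all $m_j>0$, then $W$ induces on $\mathrm{Gr}^{W^I}_l$ the weight filtration of $N'$ centred at $l$.

**(H3)** [CKS, Theorem 5.21; Ka] After rescaling the coordinates, consider the sector $y_1\ge\dots\ge y_r\ge y_{r+1}:=1$. There,
$$\|\tilde v\|^2\le C|v|_V^2\prod_j(y_j/y_{j+1})^{l_j}\qquad\text{for } v\in\bigcap_jW^{[j]}_{l_j}.$$
In particular $\|\tilde v\|^2\le C|v|_V^2\,y_*^n$ for all $v$, where $y_*$ is the maximum of $1$ and the $y_j$ with $N_j\ne0$.

**(H4)** [Sc] The Schwarz lemma for period maps gives $|\partial_{z_j}|\le C/y_j$.

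The permutations of the sector in (H3) cover a punctured polydisc, so it suffices to prove estimates on that sector.

Consider a mixed Hodge structure as in (H1). Its Hodge types lie in $[0,n]^2$. A generator $a$ of $F^n$ has type $(n,e)$ for some $e\ge0$, and $N_I^ea\ne0$. The types with second index $0$ have total multiplicity $\dim\mathrm{Gr}_F^0=1$. Therefore
$$F^j\cap W^I_l=0\ \text{ if } j>n+l,\qquad
F^{n+l}\cap W^I_l=\begin{cases}\mathbb C\,N_I^ea&\text{if } l=-e,\\0&\text{otherwise.}\end{cases}\tag{2}$$

Define $d_I$ by $a(0)\in W^I_{d_I}\setminus W^I_{d_I-1}$, and put $d(p)=d_{[r]}$.

**Lemma 1.** We have $d_I\ge0$. For small $t$ with $t_i=0$ for all $i\in I$,
$$a(t)\in W^I_{d_I}\setminus W^I_{d_I-1},\qquad N_I^{d_I}a(t)\ne0,\qquad N_I^{d_I+1}a(t)=0 .$$
Moreover, $d_I=0$ if and only if $N_ia(0)=0$ for all $i\in I$.

*Proof.* Let $t$ be $0$, or a point with $t_i=0$ exactly for $i\in I$. All the $N_j$ preserve $W^I$. So (H1) and Hodge symmetry give
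$$\sum_{j\ge1}\dim\big(F^j(t)\cap W^I_l\big)=\sum_{i\le l}\frac{n+i}2\dim\mathrm{Gr}_i^{W^I}.$$
The right side is independent of $t$, and each summand on the left is upper semicontinuous. Hence each summand equals its value at $0$ when $t$ is small. Taking $j=n$ gives $a(t)\in W^I_{d_I}$, and this persists on the closure of the set of such $t$. The condition $a(t)\notin W^I_{d_I-1}$ is open.

The remaining assertions follow from (H1), (2) and continuity. In particular, if $d_I=0$ and $i\in I$, then $N_i$ maps $F^n$ into $F^{n-1}\cap W^I_{-2}=0$. ∎

It follows that $D^\infty=\{p:d(p)>0\}$.

### Periods with bounded gradient

Put
$$M_p=\sum_IW^I_{d_I-1}+\sum_j\operatorname{im}N_j\subset V,\qquad \mathcal A_p=\{\lambda\in V^*:\lambda(M_p)=0\}.$$
Each $\lambda\in\mathcal A_p$ is monodromy invariant, and $\lambda(\Omega)=\lambda(a(t))$ is holomorphic across $D$.

Stratify $\bar X$ according to the components of $D$ through a point, counting $X$ as a stratum. By Lemma 1, $M_q\subset M_p$ for $q$ near $p$, with equality on the stratum of $p$. So the $\mathcal A_p$ are the stalks of an algebraically constructible sheaf $\mathcal A$ on $\bar X$. Its sections over an open set $U$ are certain flat sections of $\mathbb V_{\mathbb C}^*$ over $U\cap X$. Closely related quotients of limit mixed Hodge structures are used in [BFMT] to construct sections of $L$.

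Write $d=d(p)$ and define
$$\ell_p=F^{n-d}(0)\cap W_{-d}=\mathbb C\,N_{[r]}^da(0),\qquad \lambda_p=\langle\,\cdot\,,N_{[r]}^da(0)\rangle .$$

**Lemma 2.** We have $\lambda_p\in\mathcal A_p$ and $\lambda_p(a(0))\ne0$. In particular $a(0)\notin M_p$, and all the $N_j$ annihilate $\ell_p$.

*Proof.* The class of $a(0)$ in $\mathrm{Gr}^W_d$ is primitive, so $\lambda_p(a(0))\ne0$ by polarization.

Each summand of $M_p$ is built from kernels and images of morphisms, so it is a rational mixed Hodge substructure of $(V,W,F(0))$. None of them meets $F^n$ nontrivially. For $W^I_{d_I-1}$ this is the definition of $d_I$, and for $\operatorname{im}N_j$ it follows from strictness. By strictness again, $F^nM_p=0$.

Thus the type $(n,d)$ occurs in $V/M_p$. By duality and conjugation, the type $(n-d,0)$ occurs in the orthogonal complement $M_p^\perp$. Now (2) gives $\ell_p\subset M_p^\perp$. ∎

So $\ell_p$ is a line of single-valued flat sections near $p$, independent of the coordinates.

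**Lemma 3.** On the sector of (H3), put $d_j=d_{[j]}$ and $R=\prod_j(y_j/y_{j+1})^{d_j}$. Then
$$\|\Omega\|^2\asymp R,\qquad \|\lambda\|^2\le C_\lambda R^{-1}\quad(\lambda\in\mathcal A_p).$$
In particular, $\eta$ tends to $+\infty$ at each point of $D^\infty$ and is bounded near every other point of $\bar X$.

*Proof.* Write $\lambda=\langle\cdot,v\rangle$. Since $(W^I_{l-1})^\perp=W^I_{-l}$, we have $v\in\bigcap_jW^{[j]}_{-d_j}$. Also $\tilde v=v$. So (H3) bounds $\|\lambda\|$.

Next write $a(t)=a(0)+\sum_jt_jb_j(t)$, where
$$t_jb_j(t)=a(0,\dots,0,t_j,\dots,t_r)-a(0,\dots,0,t_{j+1},\dots,t_r).$$
The vector $b_j$ is bounded, and lies in $W^{[i]}_{d_i}$ for $i<j$ by Lemma 1. Apply (H3) with $l_i=d_i$ for $i<j$ and $l_i=n$ for $i\ge j$. This gives
$$\|t_j\tilde b_j\|^2\le C|t_j|^2y_j^n\prod_{i<j}(y_i/y_{i+1})^{d_i}\le C'R .$$
The same bound holds for the term $a(0)$, so $\|\Omega\|^2\le CR$. The reverse bound follows from $c\le|\lambda_p(\Omega)|\le\|\lambda_p\|\,\|\Omega\|$.

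Finally, $R\ge y_r^{d(p)}$, and $R=1$ if $d(p)=0$. ∎

A function $f$ has *bounded gradient* on $K\subset\bar X$ if $|df(v)|\le C|v|$ at all points of $K\cap X$.

**Lemma 4.** Let $\mu,\mu_0$ be sections of $\mathcal A^{\otimes k}$ near a compact set $K\subset\bar X$. Suppose that $\mu_0(\Omega^k)$ has no zero on $K$. Then
$$\frac{\mu(\Omega^k)}{\mu_0(\Omega^k)}\qquad\text{and}\qquad\log\|\Omega\|-\tfrac1k\log|\mu_0(\Omega^k)|$$
have bounded gradient on $K$. The second function differs from $\eta$ by a bounded amount there.

*Proof.* Both functions are independent of the generator $\Omega$, and the last assertion is clear. By Lemma 3 and compactness,
$$\|\mu\|+\|\mu_0\|\le Ce^{-k\eta}\le C'|\mu_0(\Omega^k)|\,\|\Omega\|^{-k}\quad\text{on }K\cap X.$$
At a given point choose $\Omega$ with $\|\Omega\|=1$ and $d\|\Omega\|=0$. By (1), the derivative of $\mu(\Omega^k)$ along $v$ is then at most $k\|\mu\|\,|v|$ in modulus, and likewise for $\mu_0$. Both gradient bounds follow. ∎

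Taking $k=1$ and $\mu_0=\lambda_p$ shows that every path converging to a point of $D^\infty$ has infinite length. This is the criterion proved in [NS], and we claim no novelty for it.

### Short paths

**Lemma 5.** We have $\delta(x_0,\cdot)\le\eta+C$ on $X$. If $p\notin D^\infty$, the $\delta$-diameter of $U\cap X$ tends to $0$ as the neighbourhood $U$ shrinks to $p$.

*Proof.* Work on the sector of (H3). If $N_ia(0)=0$, then $N_ia$ vanishes on $t_i=0$ by Lemma 1. The vector $N_ia+2\pi\sqrt{-1}\,t_i\,\partial a/\partial t_i$, which represents $\nabla_{\partial_{z_i}}\Omega$, is then divisible by $t_i$. Since $\|\Omega\|\ge c$, we obtain
$$|\partial_{z_i}|\le Ce^{-2\pi y_i}y_1^{n/2}\qquad\text{if }N_ia(0)=0. \tag{3}$$

Fix a point of the sector and an index $j$. Keep $z_{j+1},\dots,z_r$ fixed, and consider the punctured disc $z_1=\dots=z_j=\zeta$, with $s=\operatorname{Im}\zeta\ge y_{j+1}$. We claim that its circles $s=y_{j+1}$ and $s=y_j$ are joined by a path of length at most
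$$\tfrac12\sqrt{d_j}\,\log(y_j/y_{j+1})+C. \tag{4}$$

For $d_j=0$ this follows by integrating (3). Suppose $d_j\ge1$. By (H4), the part $s\le\alpha:=2y_{j+1}$ costs a bounded length, so we may assume $y_j>\alpha$.

Let $\varphi(s)$ be the mean of $-\log\|\Omega\|^2$ over the circle at height $s$. Then $\varphi''$ is the mean of $4|\partial_\zeta|^2$, so $\varphi$ is convex. By Lemma 3,
$$\varphi(s)=-d_j\log s+\text{const}+O(1),$$
with a uniform error term. Convexity then gives $s|\varphi'(s)|\le C$ for $s\ge\alpha$. With $\Lambda=\log(y_j/\alpha)$, it follows that
$$\int_\alpha^{y_j}s\varphi''\,ds=\big[s\varphi'-\varphi\big]_\alpha^{y_j}\le d_j\Lambda+C .$$
By Cauchy–Schwarz, the mean length of the radial segments is at most
$$\tfrac12\int_\alpha^{y_j}\sqrt{\varphi''}\,ds\le\tfrac12\sqrt{(d_j\Lambda+C)\Lambda}\le\tfrac12\sqrt{d_j}\,\Lambda+C'.$$
This proves (4).

By (H4), the tori $\{\operatorname{Im}z=\text{const}\}$ have uniformly bounded diameter. Using (4) for $j=1,\dots,r$ in turn, we join our point to the torus $y=(1,\dots,1)$ by a path of length at most
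$$\tfrac12\sum_j\sqrt{d_j}\log(y_j/y_{j+1})+C\le\tfrac12\log R+C\le\eta+C'.$$
Compactness of $\bar X$ gives the first assertion.

If $p\notin D^\infty$, then (3) holds for every $i$. Start at a point with all $y_i\ge T$. Lower $y_1$ to $y_2$, then lower $y_1=y_2$ to $y_3$, and so on. This reaches the set $\{y_1=\dots=y_r\ge T\}$ with length at most $C\int_T^\infty e^{-2\pi s}s^{n/2}ds$. By (3), the diameter of that set also tends to $0$ as $T\to\infty$. ∎

## 4. Periods around a fibre of $\pi$

Now assume that $L$ is semiample. Fix $k$ such that $L^k$ is the pullback of an ample line bundle on $Y$.

Let $S$ be a connected stratum, with corresponding data $N_S$, $W^S$, $d_S$. The primitive part of $\mathrm{Gr}^{W^S}_{d_S}$ is a polarized variation of Hodge structure on $S$ with unipotent local monodromy. Its top Hodge bundle is $L|_S$, with metric
$$\|\Omega\|_S^2=|\langle\Omega,N_S^{d_S}\Omega\rangle| .$$
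Let $\omega_S\ge0$ be the Chern form of this metric. As in (1), the null vectors of $\omega_S$ are those along which the line $[\Omega]\subset\mathrm{Gr}^{W^S}_{d_S}$ has zero derivative.

By Lemma 1, $L|_{\bar S}$ is a subbundle of the canonical extension of $\mathrm{Gr}^{W^S}_{d_S}$. It is therefore the canonical extension of this top Hodge bundle. The derivative of $[\Omega]$ is a morphism of holomorphic bundles on the projective manifold $\bar S$, defined on logarithmic tangent vectors, and so is algebraic.

Chern forms of Hodge metrics compute the Chern numbers of canonical extensions ([CKS, Corollary 5.23], [Ko1, Theorem 5.20]). Applying this on a log resolution gives the following.

**(H5)** If $Z\subset\bar X$ is irreducible of dimension $s$, with generic point in $S$, then $L^s\cdot Z=\int_{Z\cap S}\omega_S^s$.

Let $E$ be a fibre of $\pi$. By (H5), $\omega_S$ vanishes on every algebraic curve in $E\cap S$. It therefore vanishes on the smooth locus of every subvariety of $E\cap S$. Taking Zariski closures shows that it vanishes on every holomorphic disc in $E\cap S$.

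**Lemma 6.** The integer $d(q)$ and the line of flat sections $\ell_q$ are locally constant for $q\in E$.

*Proof.* A connected analytic space is connected by chains of holomorphic discs. So it suffices to treat a small disc in $E$ centred at an arbitrary point $p\in E$. Use the coordinates of Section 3. Let $I$ index the coordinates that vanish identically on the disc, and let $m_j>0$ be the vanishing orders of the others. Put
$$e=d_I,\qquad N'=\sum_{j\notin I}m_jN_j,\qquad\nabla'=d+\sum_{j\notin I}N_jdz_j,\qquad u=N_I^ea .$$
By Lemma 1, $u$ is nowhere zero on the disc. For $q\ne p$ on the disc, $d(q)=e$, and $\ell_q$ is spanned by $e^{\sum_{j\notin I}z_jN_j}u(q)$.

The line $[a]\subset\mathrm{Gr}_e^{W^I}$ is flat along the punctured disc. By transversality, $\nabla'a-\alpha a$ takes values in $F^{n-1}\cap W^I_{e-1}$ for some one-form $\alpha$. Hence $\nabla'u-\alpha u$ takes values in $F^{n-e-1}\cap W^I_{-e-1}$, which is zero by (2). Thus $\nabla'$ preserves the line bundle spanned by $u$. Its residue at $p$ is the nilpotent operator $N'/2\pi i$, so $N'u(0)=0$.

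We show that $e=d(p)$. The nonzero vector $u(0)$ lies in $F^{n-e}(0)\cap W_{d(p)-2e}$, so $e\le d(p)$ by (2). On the other hand, $N_I^e$ is injective on $\mathrm{Gr}_e^{W^I}$, so $N'$ annihilates the class of $a(0)$ there. By (H2),
$$a(0)\in W_e+W^I_{e-1}.$$
If $e<d(p)$, this puts $a(0)$ in $M_p$, contrary to Lemma 2.

So $e=d(p)$ and $u(0)\in\ell_p$. By Lemma 2, the constant vector $u(0)$ is $\nabla'$-flat. The line bundle spanned by $u$ has zero residue, so it has a flat holomorphic generator with the same value $u(0)$ at $p$. A flat holomorphic section vanishing at $p$ is zero, because the residue is nilpotent. Hence $u$ spans $\ell_p$ on the whole disc, and $\ell_q=\ell_p$. ∎

The fibres of $\pi$ are connected, so Lemma 6 gives $D^\infty=\pi^{-1}\pi(D^\infty)$.

Put $\mathcal B=\pi_*(\mathcal A^{\otimes k})$. Since $\pi$ is proper and algebraic, $\mathcal B$ is algebraically constructible [Di, Theorem 4.1.5], and
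$$\mathcal B_b=H^0(\pi^{-1}(b),\mathcal A^{\otimes k}).$$

**Lemma 7.** For each $b\in Y$ there is $\mu_b\in\mathcal B_b$ whose germ at every $q\in\pi^{-1}(b)$ is a nonzero multiple of $\lambda_q^{\otimes k}$.

*Proof.* By Lemma 6, the lines $\mathbb C\lambda_q$ form a rank one local system on $E=\pi^{-1}(b)$. Let $\lambda$ be a local flat generator, and let $\sigma$ trivialize $L^k$ near $E$. We claim that the nowhere zero holomorphic function $\lambda^{\otimes k}(\sigma)$ is locally constant on $E$.

It suffices to check this along each irreducible algebraic curve $\Gamma\subset E$. Let $S$ be the stratum containing its generic point. Along $\Gamma\cap S$ the line $[\Omega]$ is flat, and $\lambda$ induces a flat functional on $\mathrm{Gr}^{W^S}_{d_S}$. So $[\Omega]/\lambda(\Omega)$ is flat, and its norm is locally constant.

Thus, near each point of the normalization of $\Gamma$,
$$\log\|\sigma\|_S=\log|\lambda^{\otimes k}(\sigma)|+\text{const}.$$
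This holds also on punctured neighbourhoods of the finitely many points outside $S$. The left side is single-valued, so it extends to a harmonic function on a compact Riemann surface. It is constant, and the claim follows.

The local sections $\lambda^{\otimes k}$, divided by these constants, glue to the required $\mu_b$. ∎

For $\mu\in\mathcal B_b$, the function
$$f_\mu=\mu(\Omega^k)/\mu_b(\Omega^k)$$
is holomorphic near $\pi^{-1}(b)$. Since $\pi_*\mathcal O_{\bar X}=\mathcal O_Y$, it descends to a neighbourhood of $b$. By Lemma 4, it has bounded gradient over a smaller neighbourhood.

We do not need these functions to separate all points near $b$. The following generic statement suffices.

**Lemma 8.** Every irreducible subvariety $Z\subset Y$ of dimension $s>0$ has a smooth dense Zariski open subset $Z^\circ$ with the following property. For each $b\in Z^\circ$, the functions $f_\mu$, $\mu\in\mathcal B_b$, define an immersion of $Z$ at $b$.

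*Proof.* Choose an irreducible $\tilde Z\subset\bar X$ mapping generically finitely onto $Z$, and let $S$ contain its generic point. Since $L^s\cdot\tilde Z>0$, (H5) shows that $\omega_S|_{\tilde Z}$ is positive definite somewhere. Its kernel is that of an algebraic bundle map, so it is positive definite on a dense Zariski open set.

Choose $Z^\circ$ smooth and so small that:

- $\mathcal B|_{Z^\circ}$ is locally constant;
- each $b\in Z^\circ$ has a preimage $p\in\tilde Z\cap S$ at which $\pi|_{\tilde Z}$ is a local isomorphism onto $Z$ and $\omega_S|_{\tilde Z}$ is positive definite.

For $q,q'\in\tilde Z$ near $p$, put
$$P(q,q')=\langle a(q),N_S^{d_S}a(q')\rangle=\lambda_{q'}(a(q)).$$
This function is nonzero, holomorphic in $q$ and antiholomorphic in $q'$. Also $|P(q,q)|=\|\Omega(q)\|_S^2$.

Represent a basis of $\mathcal B_b$ by sections over a neighbourhood $U$ of $b$. By local constancy, these sections span $\mathcal B_{\pi(q')}$ for all $q'\in\tilde Z$ near $p$. So some linear combination $\mu$ of them has germ $\mu_{\pi(q')}$ at $\pi(q')$. Being flat, $\mu$ is a constant multiple of $\lambda_{q'}^{\otimes k}$ on a fixed polydisc about $p$. Hence, for every $q'$ near $p$, the function
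$$q\longmapsto\big(P(q,q')/P(q,p)\big)^k$$
is the restriction to $\tilde Z$ of one of the $f_\mu$.

Suppose $v\in T_p\tilde Z$ is annihilated by all $df_\mu$. Then $\partial_v\log P(\cdot,q')$ is independent of $q'$. Differentiating in $q'$ along $\bar v$ gives $\omega_S(v,\bar v)=0$. So $v=0$. ∎

## 5. Proof of Theorem B

Fix a metric inducing the classical topology of the compact space $Y$.

**(a)** We prove the following statement.

$(*)$ *For every $\varepsilon>0$ there is $\tau>0$ such that every path in $X$ of length at most $\tau$ has image in $Y$ of diameter at most $\varepsilon$.*

Call a compact set $K\subset Y$ *null* if it has more than one point and is a Hausdorff limit of sets $\pi(\gamma_\nu)$, where the $\gamma_\nu$ are paths in $X$ whose lengths tend to $0$. If $(*)$ fails, a null set exists, since the nonempty compact subsets of $Y$ form a compact space.

Null sets can be localized. Let $b\in K$, and let $B$ be a closed ball about $b$, so small that $K\not\subset B$. Choose points on $\gamma_\nu$ whose images tend to $b$. From these points follow $\gamma_\nu$, in a suitable direction, until the image first reaches distance from $b$ equal to the radius of $B$. A subsequence of these subpaths gives a null set
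$$K'\subset K\cap B,$$
and the subpaths lie in $\pi^{-1}(B)$.

By Noetherianity, choose a null set $K$ whose Zariski closure $Z$ is minimal. Localizing at a point of $K$ that lies on only one component of $Z$ shows that $Z$ is irreducible. It has positive dimension, and $K$ meets the set $Z^\circ$ of Lemma 8.

Take $b\in K\cap Z^\circ$, and let $\mu$ run over a basis of $\mathcal B_b$. Choose $B$ so small that the $f_\mu$ separate the points of $Z\cap B$ and have bounded gradient on $\pi^{-1}(B)$. Their oscillations along the subpaths defining $K'$ tend to $0$. So they are constant on $K'\subset Z\cap B$. This contradicts the fact that $K'$ has more than one point, and proves $(*)$.

**(b)** The upper bound is Lemma 5. By Lemmas 4 and 7, $Y$ has a finite open cover such that, over each member, $\eta$ differs by a bounded amount from a function with bounded gradient.

Apply $(*)$ with $\varepsilon$ smaller than a Lebesgue number of this cover. A path of length at most $\tau$ then lies over one member, so $\eta$ changes along it by at most a fixed constant $C$. Subdividing an arbitrary path gives
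$$|\eta(x)-\eta(x_0)|\le C\big(1+\delta(x_0,x)/\tau\big).$$

**(c)** Put $\hat Y=Y\setminus\pi(D^\infty)$, so that $\pi^{-1}(\hat Y)=\bar X\setminus D^\infty$. By Lemma 5, $\delta$ extends to a continuous pseudo-distance on $\bar X\setminus D^\infty$.

We show that it vanishes on each fibre $E$ over $\hat Y$. Let $\gamma$ be a compact smooth arc in $E\cap S$, contained in a small chart centred at a point $p$ of $\gamma$. Here $d_S=0$, so $\ell_q=\mathbb Ca(q)$ along $\gamma$. Normalize $\Omega$ by $\lambda_p(\Omega)=1$. By Lemma 6, $a$ is then constant on $\gamma$.

Translate $\gamma$ into $X$ by setting the coordinates that define $S$ equal to a small $\epsilon>0$. The derivative of $a$ along the translate is $O(\epsilon)$. By (1), (H3) and Lemma 3, the translate has length $O(\epsilon|\log\epsilon|^{n/2})$. So the endpoints of $\gamma$ are at distance zero. By continuity, $\delta$ vanishes on each irreducible curve in $E$. Since $E$ is connected and projective, $\delta$ vanishes on $E$.

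As $\pi$ is proper, $\delta$ descends to a continuous pseudo-distance $\hat\delta$ on $\hat Y$. By (a) and the density of $\pi(X)$, the inclusion $(\hat Y,\hat\delta)\to Y$ is uniformly continuous. So $\hat\delta$ is a distance, and it induces the classical topology.

By (b) and Lemma 3, a $\delta$-bounded subset of $X$ has no accumulation point on $D^\infty$. Hence closed bounded subsets of $(\hat Y,\hat\delta)$ are compact. This space is therefore complete, and it contains $\pi(X)$ densely. ∎

**Remark.** The space $M_p$ is rational. So near $p\in D^\infty$ there is an integral flat class $\gamma\in M_p^\perp$ with $Q(a(0),\gamma)\ne0$. By Lemma 3, its Hodge norm and its "mass" $|Q(\Omega,\gamma)|/\|\Omega\|$ are both comparable to $e^{-\eta}$. By (b), they lie between $ce^{-C\delta(x_0,\cdot)}$ and $Ce^{-\delta(x_0,\cdot)}$. This is the exponential decay predicted by the distance conjecture (see [GPV]), measured in the global geodesic distance.

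## 6. Proof of Theorem A

### Parts 1 and 2

Let $X$ be a component of the coarse moduli space over $\mathcal M$ with a level 3 structure on the primitive middle cohomology lattice. Then $\mathcal M=X/G$ for a finite group $G$.

An automorphism of a polarized Calabi–Yau manifold has finite order. If it preserves the level structure, it acts trivially on the lattice, and hence on the polarized deformation space by local Torelli. So $X$ is smooth and carries the variation $\mathbb V$ of primitive middle cohomology. Choose a $G$-equivariant projective compactification $\bar X$ with simple normal crossing boundary. The local monodromies are quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent.

Some generically finite cover of $\bar X$ carries a family over a dense open set. The pullback of $L$ to a log resolution of that cover is semiample by [BFMT, Corollary 1.8]. Semiampleness descends under surjective morphisms of normal projective varieties [Fu], so $L$ is semiample.

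By [BFMT, Theorem 1.7], $\mathcal M^{BB}$ is the Proj of the ring of sections of moderate growth. Thus
$$\mathcal M^{BB}=\operatorname{Proj}\bigoplus_jH^0(\bar X,L^j)^G=Y/G .$$
The distance on $\mathcal M$ is the quotient of the distance on $X$ by the finite isometry group $G$. So Theorem B gives parts 1 and 2, with $\widehat{\mathcal M}=\hat Y/G$.

### Bounded distance implies bounded diameter

By part 2, it suffices to prove
$$\operatorname{diam}(Z_x)\le Ce^{2\eta(x)}\qquad(x\in\mathcal M). \tag{5}$$
We adapt the one-parameter argument of Rong and Zhang [RZ].

Weak semistable reduction [AK] gives a projective manifold $T$, a generically finite surjection $T\to\bar X$, and a flat toroidal projective morphism $f:\mathcal Z\to T$ with the following properties. The fibres are reduced, $\mathcal Z$ has rational Gorenstein singularities, and the general fibre $\mathcal Z_t$ maps birationally onto the corresponding Calabi–Yau manifold $Z_t$.

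By [Ko2, Theorem 2.6], all $R^if_*\omega_{\mathcal Z/T}$ are locally free, and $f_*\omega_{\mathcal Z/T}$ is the pullback of $L$. In particular, $f_*\omega_{\mathcal Z/T}$ commutes with base change. So a local generator $\Omega$ near $t_0\in T$ is nonzero at some smooth point of $\mathcal Z_{t_0}$. Near that point $f$ is a projection $B\times U\to U$, where $B\subset\mathbb C^n$ is a ball and $\Omega$ is bounded away from zero.

For general $t\in U$, let $\omega_t$ be the pullback to $\mathcal Z_t$ of the Ricci-flat form. Fix a Fubini–Study form $\beta$ on $\mathcal Z$. The integral $\int_{\mathcal Z_t}\omega_t\wedge\beta^{n-1}$ is a fixed intersection number, and $\omega_t^n$ is a fixed multiple of $\Omega_t\wedge\bar\Omega_t/\|\Omega_t\|^2$. With respect to the Euclidean structure of $B$, we obtain
$$\int_B\operatorname{tr}\omega_t\,dV\le C,\qquad\omega_t^n\ge ce^{-2\eta}\,dV .$$

Averaging over straight segments in $B$, the first inequality gives
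$$\int_{B\times B}\operatorname{dist}_{\omega_t}(u,v)^2\,dV(u)\,dV(v)\le C.$$
Hence half of $B$ maps into a geodesic ball of $Z_t$ whose radius $\rho$ is independent of $t$. By the second inequality, that ball has volume at least $ce^{-2\eta}$.

For nonnegative Ricci curvature, the linear volume growth estimate of Calabi and Yau gives
$$\operatorname{Vol}(Z_t)\ge c_n\,\frac{\operatorname{diam}(Z_t)}{\rho}\,\operatorname{Vol}(\text{ball of radius }\rho).$$
The total volume is fixed. So (5) holds for general $t\in U$, and then everywhere by compactness of $T$ and continuity.

### The converse, and part 4

We use three known results.

- The variety $\mathcal M_m$ is quasi-projective, and a power of the Hodge bundle descends to an ample line bundle on it ([Vi, §8], [Zh, §3]). Taking powers of the polarization gives morphisms $\mathcal M_m\to\mathcal M_{mm'}$.
- A subset of $\mathcal M$ with bounded Ricci-flat diameters is relatively compact in $\mathcal M_m$ for sufficiently divisible $m$ ([DS]; see [Zh, §2.2]).
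- In a one-parameter degeneration whose central fibre is a Calabi–Yau variety, the origin is at finite Weil–Petersson distance [W1].

Let $\Gamma_m\subset\mathcal M_m\times\mathcal M^{BB}$ be the closure of the diagonal of $\mathcal M$. Each point of $\Gamma_m$ is the centre of a curve germ whose other points lie in $\mathcal M$. After finite base change, this germ carries a family whose central fibre is a Calabi–Yau variety. By the third result and part 1,
$$\Gamma_m\subset\mathcal M_m\times\widehat{\mathcal M}.$$
The projection $\Gamma_m\to\mathcal M_m$ is proper. So a subset of $\mathcal M$ that is relatively compact in $\mathcal M_m$ is relatively compact in $\widehat{\mathcal M}$, hence $\delta$-bounded. With the second result, this completes part 3.

For a curve germ as above, the total space of the family has rational Gorenstein singularities, since the central fibre does. After a base change making the monodromy unipotent, its Hodge bundle is therefore the canonical extension [Ko2]. Thus the identification over $\mathcal M$ of the two ample Hodge $\mathbb Q$-line bundles, from $\mathcal M_m$ and from $\mathcal M^{BB}$, has no zero or pole along any such germ. Their pullbacks to the normalization of $\Gamma_m$ agree.

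Consequently, a complete curve in $\Gamma_m$ contracted by one projection would be contracted by both, which is impossible. In particular, $\Gamma_m\to\mathcal M_m$ is finite and birational.

Let $b\in\widehat{\mathcal M}$, and let $U$ be a relatively compact neighbourhood of $b$. By (5) and the second result, $U\cap\mathcal M$ is relatively compact in some $\mathcal M_m$. Then $\Gamma_m\to\widehat{\mathcal M}$ is proper over $U$. It contracts no complete curve, so it is finite over $U$. By normality, it is an isomorphism there. Thus the rational map $\widehat{\mathcal M}\dashrightarrow\mathcal M_m$ is regular at $b$.

The domains of these rational maps are Zariski open, increase with divisibility of $m$, and cover $\widehat{\mathcal M}$. By Noetherianity, the map is regular everywhere for sufficiently divisible $m$. Then $\widehat{\mathcal M}\cong\Gamma_m$ is normal, and is finite and birational over $\mathcal M_m$. This proves part 4. ∎
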